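# The Sullivan conjecture for complete intersections

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that smooth complex complete intersections of any dimension $n\ge3$ are classified up to diffeomorphism by their total degree, Pontryagin classes and Euler characteristic. For even $n$, every isomorphism between their cohomology rings that preserves Pontryagin classes is induced by a diffeomorphism.

## 1. Introduction

Let $X_n(\underline d)\subset\mathbb{CP}^{n+k}$ be a smooth complete intersection of multidegree $\underline d=(d_1,\dots,d_k)$, with hyperplane class $x$. Its Pontryagin classes are integer multiples of powers of $x$. These integers, the total degree $d=d_1\cdots d_k$ and the Euler characteristic form its *Sullivan data*. The Sullivan conjecture (see [CN]) asserts that for $n\ge3$ these data determine the diffeomorphism type.

The best previous results are as follows.

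* The conjecture holds for $n=3$ by Wall and Jupp [Wa, Ju]. It holds for $n=4$ by Crowley and Nagy [CN], building on Fang and Klaus [FK].
* Shen [Sh] proved it for $n=5,6$, for spin complete intersections with $n=7$, and for odd total degree with $n=7,8,9$.
* Kreck and Traving [Kr, Theorem A] proved it when $\nu_p(d)\ge\frac{2n+1}{2(p-1)}+1$ for all primes with $p(p-1)\le n+1$.
* Up to homeomorphism it holds for $n\le7$ [FW], and when $d$ has no prime factors that are small relative to $n$ [Fa].

We prove it in full.

**Theorem 1.** *For every $n\ge3$, complete intersections of complex dimension $n$ with the same Sullivan data are orientation-preservingly diffeomorphic.*

Since rational Pontryagin classes are topological invariants, it follows that homeomorphic complete intersections of dimension $n\ge 3$ are diffeomorphic. In even dimensions we can also prescribe the action on cohomology.

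**Theorem 2.** *Let $X,X'$ be complete intersections of even complex dimension $n\ge4$. Every graded ring isomorphism $H^*(X';\mathbb Z)\to H^*(X;\mathbb Z)$ that preserves Pontryagin classes is induced by a diffeomorphism $X\to X'$.*

Theorem 2 uses Nagy's realisation principle [N1, N2]: a normal bordism and an isomorphism of extended intersection forms together produce a diffeomorphism inducing that isomorphism. Nagy applies it to the trivial bordism and obtains the case $X=X'$ of Theorem 2. We construct the bordism needed to apply it to two different complete intersections. For the mere existence of a diffeomorphism, in either parity, this bordism can be combined with Kreck's cancellation theorem.

The bordism is constructed one prime at a time. Traving's argument shows that the obstruction has Adams filtration at least $\nu_p(d)$, and filtration about $n/(p-1)$ forces it to vanish. There are three further ingredients.

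1. If the entries of the two multidegrees have the same $p$-adic valuations, the Segal conjecture removes the obstruction. The use of the Segal conjecture in this problem is due to Crowley and Nagy [CN].
2. Otherwise, equality of the Pontryagin classes forces $\nu_p(d)$ to be large (§5).
3. Pulling back along the degree $p$ self-map of $\mathbb{CP}^\infty$ supplies the missing filtration (§4). This allows an induction in which the degrees are repeatedly divided by $p$ (§6).

## 2. Reduction to twisted cohomotopy

Write $P^n=\mathbb{CP}^n$, $P=\mathbb{CP}^\infty$ and $L=\mathcal O(1)$. Virtual bundles are regarded as oriented real bundles, normalised to have rank $0$.

For such a bundle $V$ over $Y$ and a spectrum $Z$, let $\Gamma(Y;V;Z)$ be the spectrum of sections of the family $S^V\wedge Z$. Let $\Gamma(Y,A;V;Z)$ be the fibre of restriction to $A$. A *section* means an element of $\pi_0$. Sections can be multiplied. A section of $S^V$ has a fibrewise degree, and it is invertible if its degree is a unit.

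Let $y_e\in\widetilde{KO}(P)$ be the class of $L^e$, and put $y=y_1$. Complexification identifies $y_e$ with $L^e+L^{-e}-2$. This is a monic polynomial of degree $e$ in $y$, with Chern character

$$y_e=\sum_{a\ge1}\frac{2e^{2a}}{(2a)!}z^a,\qquad z=x^2.\tag{2.1}$$

Put $l_0=\lfloor n/2\rfloor+1$. We use the following standard facts [Fu].

* $KO(P)=\mathbb Z[[y]]$, and restriction to $KO(P^n)$ is onto. Its kernel is $(y^{l_0})$, except when $n\equiv1\pmod4$, where it is $(2y^{l_0},y^{l_0+1})$.
* $[P^n,SO]=0$. So an isomorphism of oriented stable bundles over $P^n$, if it exists, is unique up to homotopy. We call it *the linear isomorphism*.

The fibrewise $e$-th power map $L\to L^e$ defines a section $\varphi_e$ of $S^{y_e-y}$ over $P$, of degree $e$. Put

$$V_{\underline d}=\sum_a(y_{d_a}-y),\qquad\varphi_{\underline d}=\prod_a\varphi_{d_a}.$$

Fix $n\ge3$ and multidegrees $\underline d,\underline d'$ with the same total degree and Pontryagin classes. Pad them with $1$'s so that both have length $k$. The formula $p(X_n(\underline d))=(1+x^2)^{n+k+1}\prod(1+d_a^2x^2)^{-1}$ shows that their even power sums agree in degrees at most $n$. By (2.1),

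$$\zeta:=V_{\underline d'}-V_{\underline d}\in y^{l_0}\mathbb Z[y].$$

We define a spectrum $M$ and a map $\theta:S^{V_{\underline d}}\to S^{V_{\underline d'}}\wedge M$ over $P^n$.

* If $\zeta|_{P^n}=0$, let $M$ be the sphere spectrum and $\theta$ the linear isomorphism.
* Otherwise $n\equiv1\pmod 4$, and $\zeta|_{P^n}$ is pulled back from the generator of $\pi_{2n}BO=\mathbb Z/2$. This lifts $-\zeta|_{P^n}$ to the $(2n-1)$-connected cover $BO\langle2n\rangle$. The lift defines $\theta$, with $M=MO\langle2n\rangle$. At odd primes the lift is null, so there $\theta$ is the linear isomorphism followed by the unit of $M$.

**Theorem 3.** $\theta\varphi_{\underline d}=\varphi_{\underline d'}$ *in* $\pi_0\Gamma(P^n;V_{\underline d'};M)$.

*Proof of Theorems 1 and 2 from Theorem 3.* Choose generic forms $f_a$ of degree $d_a$ on $P^n$. The equations $t_a^{d_a}=f_a$ define a smooth complete intersection $X=X_n(\underline d)$. It lies in $P^{n+k}\setminus P^{k-1}$, the total space of $kL$ over $P^n$. It is the transverse zero set of the fibrewise map $(t_a)\mapsto(t_a^{d_a}-f_a)$, which is properly homotopic to $(t_a)\mapsto(t_a^{d_a})$. So Atiyah duality identifies $\varphi_{\underline d}|_{P^n}$ with the bordism class of $X\to P^n$, with normal bundle pulled back from $V_{\underline d}-(n+1)y$. This description is due to Crowley and Nagy [CN, §5].

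Let $B=P\times BO\langle n+1\rangle$, equipped with the sum of $V_{\underline d'}-(n+1)y$ and the universal bundle. By Theorem 3, $X$ and $X'=X_n(\underline d')$ have bordant normal maps to $B$. These maps are $n$-connected by the Lefschetz theorem, so they are normal $(n-1)$-smoothings.

Kreck's theorem [Kr, Proposition 10], in the form [CN, Proposition 1.9], says that complete intersections of dimension $n\ge3$ with equal Euler characteristics and bordant normal $(n-1)$-smoothings over $B$ are orientation-preservingly diffeomorphic. It excludes the multidegrees $(1),(2),(2,2)$, but each of these is determined by its Sullivan data [CN, Remark 1.10]. This proves Theorem 1.

Let $\Phi$ be as in Theorem 2. Complex conjugation gives a self-diffeomorphism of $X$ sending $x$ to $-x$ [N2, Lemma 8.1], so we may assume $\Phi(x')=x$. Since total degrees are positive, $\Phi$ then preserves orientations, and the Sullivan data agree. So the bordism above exists.

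The dual of $\Phi$ is an isomorphism $H_n(X)\to H_n(X')$. It preserves intersection forms and commutes with the maps to $H_n(B)=\mathbb Z$. Nagy's theorem [N2, Theorem 1.1] says that any such isomorphism between normally bordant normal $(n-1)$-smoothings is induced by a diffeomorphism over $B$, provided that $n\ge 4$ is even, $B$ is simply connected, and $H_n(B),H_{n-1}(B)$ are free. These hypotheses hold. The resulting diffeomorphism pulls $x'$ back to $x$. Outside degree $n$ the cohomology is torsion-free and rationally spanned by powers of $x$, so the diffeomorphism induces $\Phi$. ∎

The group in Theorem 3 is finitely generated, so it suffices to prove the theorem at each prime. **From now on everything is localised at a fixed prime $p$**, with valuation $\nu$.

## 3. Models and Adams filtration

Put $\beta=2/(p-1)$, so that $p\beta=\beta+2$. Let $R=\mathbb Z_{(p)}[[y]]$ and $R_+=yR$. Let $\mathfrak a_l$ be the kernel of restriction to $P^{2l-1}$. Thus $\mathfrak a_l=y^lR$, except that $\mathfrak a_l=(2y^l,y^{l+1})$ when $p=2$ and $l$ is odd. Let $\psi:P\to P$ classify $L^p$. It induces the Adams operation $\psi^p$ on $R$.

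Let $q=3$ if $p=2$, and let $q>1$ be a primitive root modulo $p^2$ otherwise. Put $\Psi=\psi^q-1$. On $y\mathbb Q[[y]]$ this operator is invertible and triangular, with diagonal entries $q^{2a}-1$. We have

$$\nu(q^{2a}-1)=\begin{cases}3+\nu(a)&p=2,\\1+\nu(a)&p\text{ odd},\ \beta a\in\mathbb Z,\\0&\text{otherwise}.\end{cases}\tag{3.1}$$

Hence $J_l=R_+/(\Psi R_++y^lR)$ is a finite $p$-group, and

$$(\Psi R_++\mathfrak a_l)\cap y^lR=\mathfrak a_l.\tag{3.2}$$

If $p\nmid u$, then $y_u-y\in\Psi R_+$. Indeed, the class of $y_u$ in $J_l$ is $p$-adically continuous in $u$ and unchanged by $u\mapsto\pm qu$, and the numbers $\pm q^a$ are dense in $\mathbb Z_p^\times$. So $\Psi^{-1}(y_u-y)$ is integral modulo every $y^l$.

### Models

The Adams conjecture [Qu] says that $\Psi$ followed by the $J$-map is null on $BSO_{(p)}$. Fix a based null-homotopy. It gives, naturally in the bundle $E$, a degree one section $\alpha(E)$ of $S^{\Psi E}$.

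The reduced stable cohomotopy group $\tilde\pi^0(P)$ vanishes. To see this, note that $P$ is $p$-adically the colimit of the spaces $BC_{p^a}$. By the Segal conjecture [Ca], $\tilde\pi^0(BC_{p^a})$ is the $p$-completed augmentation ideal of the Burnside ring. The restriction maps between these ideals are divisible by $p$, so their limit is zero. The $\lim^1$ term vanishes because the groups involved are profinite.

Consequently **a degree one section of $S^V$ over $P$ is unique if it exists**. In particular $\alpha(A+A')=\alpha(A)\alpha(A')$ for $A,A'\in R_+$.

Let $\underline e$ be a multidegree of total degree $p^vu$, with $p\nmid u$. A *model* of $\underline e$ is a pair

$$(V,\varphi)=\big(V_{\underline e}+\Psi A,\ u^{-1}\alpha(A)\varphi_{\underline e}\big),\qquad A\in R_+.$$

Its section has degree $p^v$.

Let $\underline e^+$ consist of the numbers $e_a/p$ for those $e_a$ divisible by $p$, and let $r$ be its length. If $(V_1,\varphi_1)$ is a model of $\underline e^+$, then the models of $\underline e$ are exactly the pairs

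$$\big(r(y_p-y)+\psi^pV_1+\Psi A,\ \ \alpha(A)\,\varphi_p^r\,\psi^*\varphi_1\big),\qquad A\in R_+.\tag{3.3}$$

This follows from $\varphi_{pe}=\varphi_p\cdot\psi^*\varphi_e$ and from uniqueness, which gives $u^{-1}\varphi_u=\alpha(\Psi^{-1}(y_u-y))$ for $p\nmid u$.

### The vanishing line

Let $H=H\mathbb F_p$, let $I$ be the fibre of $S\to H$, and write $I^s=I^{\wedge s}$. A map to $Z$ has Adams filtration at least $s$ if and only if it lifts to $Z\wedge I^s$. For an $H$-module $Z$, the Thom isomorphism gives a natural identification

$$\pi_*\Gamma(Y,A;V;Z)=\operatorname{Hom}(H_*(Y,A;\mathbb F_p),\pi_*Z).\tag{3.4}$$

In particular $\varphi_p$ lifts to a section $\tilde\varphi_p$ with coefficients in $I$. So the section of a model of degree $p^v$ lifts to $I^v$. This is Traving's observation.

Put

$$\sigma(l)=\begin{cases}2l&p=2,\ l\text{ even},\\ \lfloor\beta l\rfloor+1&\text{otherwise}.\end{cases}$$

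We use the classical vanishing theorem for the Adams $E_2$-term of the sphere [Ra, Theorem 3.4.5]. For odd $p$, $\operatorname{Ext}^{s,t}$ vanishes when $0<t-s<2(p-1)s-2$. For $p=2$, it vanishes when $0<t-s<2s-3$, and when $0<t-s<2s-1$ if $4\mid s$. Hence it vanishes for $0<t-s\le4l-2$ and $s\ge\sigma(l)$.

**Lemma 3.1.** *Let $m\le2l-1$, $v\ge0$, $g\ge1$ and $v+g\ge\sigma(l)$. An element of $\pi_0\Gamma(P^m;V;I^v)$ that has degree zero and lifts to $I^{v+g}$ is zero. If $p=2$ and $5\le m\equiv1\pmod4$, the same holds with the coefficients smashed with $MO\langle2m\rangle$.*

*Proof.* Let $Z$ be $S$ or $MO\langle2m\rangle$, and put $Y=\Gamma(P^m;V;Z)$. The spectrum $Y'=\Gamma(P^m,*;V;S)$ has cells in dimensions $-2,-4,\dots,-2m$. So $\operatorname{Ext}^{s,s}(Y')=0$ for $s\ge\sigma(l)$. The same holds for $Y'\wedge Z$: in the second case $Y'\wedge(Z/S)$ is connective with $\pi_0=\mathbb Z/2$, so its $\operatorname{Ext}^{s,s}$ vanishes for $s\ge1$. Therefore the degree map $Y\to Z\to H\mathbb Z_{(p)}$ is injective on $\operatorname{Ext}^{s,s}$ for $s\ge\sigma(l)$.

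Suppose our element lifts to $Y\wedge I^s$, with $s\ge v+g$. As its degree is zero, the lift represents zero in $\operatorname{Ext}^{s,s}(Y)$. So the image of the lift in $Y\wedge I^{s-1}$ lifts to $Y\wedge I^{s+1}$. Since $s-1\ge v$, the element has infinite Adams filtration in $\pi_0(Y\wedge I^v)$. This spectrum is bounded below and of finite type, so the element is zero. ∎

Let $(V,\varphi)$ and $(V',\varphi')$ be models of degree $p^v$, with $V'-V\in\mathfrak a_l$. Call them *$l$-matched* if $\varphi$ and $\varphi'$ have lifts to $I^v$, defined over all of $P$, that agree over $P^{2l-1}$ under the linear isomorphism.

**Corollary 3.2.** *If $v\ge\sigma(l)$, any two such models are $l$-matched.*

*Proof.* Choose lifts. By Lemma 3.1, their difference over $P^{2l-1}$ dies in $I^{v-1}$. So it is the boundary of an element of $\pi_1\Gamma(P^{2l-1};V';I^{v-1}\wedge H)$. By (3.4) this element extends over $P$. Alter the lift of $\varphi'$ by the boundary of the extension. ∎

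## 4. Pulling back along $\psi$ raises filtration

In this section fix integers $1\le k<l\le pk$. Put $T=P^{2l-1}/P^{2k-1}$, and let $b=ko\langle4k\rangle$ be the $4k$-connective cover of $ko$. By the facts in §2, $[T,b]=\mathfrak a_k/\mathfrak a_l$. Homology has coefficients in $\mathbb F_p$.

The use of a tower of covers of $BO$ to control the Adams filtration of $J$ goes back to Stolz [Sz]; see also [BHS].

**Lemma 4.1.** *If $Z$ is $c$-connective with $c\ge2$, then $\Omega^\infty(Z\wedge I)\to\Omega^\infty Z$ is zero on reduced homology in degrees below $pc$.*

*Proof.* The diagonals and the counit define a natural map

$$\Sigma^\infty\Omega^\infty Z\longrightarrow\prod_{0<i<p}(Z^{\wedge i})_{h\Sigma_i}.$$

The target has homology $\bigoplus_{0<i<p}\operatorname{Sym}^iH_*Z$. We claim that the fibre has no homology below degree $pc$. The lemma then follows by naturality, because $Z\wedge I\to Z$ is zero on homology.

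First let $Z=\Sigma^\infty Y$, with $Y$ a $(c-1)$-connected space. Below degree $pc$, $H_*(\Omega^\infty Z)$ is the free graded commutative algebra on $\tilde H_*Y$ [CLM, Part I]. The $i$-th component of our map kills products of more than $i$ generators, and multiplies products of $i$ generators by $i!$. So the map is surjective on homology, and bijective below degree $pc$. This proves the claim for suspension spectra.

In general, $Z$ is the realisation of the simplicial spectrum $(\Sigma^\infty\Omega^\infty)^{\bullet+1}Z$, whose terms are of this form. Both functors commute with realisations of connective spectra, so the claim follows. ∎

**Lemma 4.2.**

(a) *Two elements of $[T,b\wedge I^g]$ with the same image in $[T,b]$ have the same image in $[T,b\wedge I^{g-1}]$.*

(b) *The class in $[T,b]$ of a monomial $cy^a\in\mathfrak a_k$ has Adams filtration at least $\nu(c)+\lfloor\beta(a-k)\rfloor$ if $p$ is odd, and at least $\nu(c)+2(a-k)-1$ if $p=2$.*

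*Proof.* (a) It suffices to show that the Adams spectral sequence of $b\wedge DT$ collapses at $E_2$, where $DT$ is the dual of $T$. For odd $p$, $b$ is a sum of even suspensions of the Adams summand, so the $E_2$-term lies in even stems.

Let $p=2$. The space $T$ is the Thom space of the spin bundle $2kL$ over $P^{2(l-k)-1}$. So $ko\wedge T\simeq\Sigma^{4k}ko\wedge P^{2(l-k)-1}_+$ as $ko$-modules. We have $P^{2i}/P^{2i-2}\simeq\Sigma^{4i-2}C\eta$ stably, $ko\wedge C\eta\simeq ku$, and $\pi_{\rm odd}ku=0$. Hence this module splits as a sum of suspensions of $ko$ and $ko\wedge C\eta$. It follows that $b\wedge DT$ is a sum of suspensions of $b$ and $b\wedge C\eta$.

Now $b$ is a suspension of $ko$ or $ksp$, whose Adams spectral sequences collapse. So does that of $ku$. The $E_2$-term for $ksp\wedge C\eta$ is $\operatorname{Ext}$ over $E[Q_0,Q_1]$ of the desuspended augmentation ideal, which lies in even stems.

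(b) For odd $p$, $y^a$ lifts to $ko\langle4a\rangle$. Each map $ko\langle i+2(p-1)\rangle\to ko\langle i\rangle$ is multiplication by $v_1$ and has positive filtration. This gives the bound.

For $p=2$, the cohomology of every connective cover of $ko$ is cyclic over the Steenrod algebra [St]. So each nontrivial map in the Whitehead tower has positive filtration. For $a>k$, the class $y^a$ lifts to $ko\langle4a\rangle$ if $a$ is even, and to $ko\langle4a-2\rangle$ if $a$ is odd. In either case at least $2(a-k)-1$ nonzero homotopy groups are passed. For $a=k$, use $2y^k\in\mathfrak a_k$. ∎

### Approximate orientations

Put $B_s=\Omega^\infty(b\wedge I^s)$. The stable operation $\Psi$ acts on this tower. Give $B_s$ a minimal $p$-local cell structure, and let $C_s$ be its $(4l-1)$-skeleton. The homology of each skeleton injects into that of $B_s$. Since $4l-1<4pk$, Lemma 4.1 shows that the cellular maps $C_{s+1}\to C_s$ are zero on reduced homology. For a complex of dimension at most $4l-2$, homotopy classes of maps to $C_s$ and to $B_s$ are the same.

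Let $\gamma$ denote the universal bundle on $B_0$ and its pullbacks. Put $Q_s=S/I^s$. Then $Q_0=0$, and $Q_{s+1}\to Q_s$ has fibre $I^s\wedge H$.

We choose sections $o_s$ of $S^\gamma\wedge Q_s$ over $C_{s-1}$, identified with the unit at the base point, such that $o_{s+1}$ lifts the pullback of $o_s$ relative to the base point. Take $o_1$ to be the Thom class. The obstruction to lifting $o_s$ lies in $\pi_{-1}\Gamma(C_{s-1},*;\gamma;I^s\wedge H)$, and it dies on $C_s$ by (3.4). We also write $o_s$ for pullbacks of $o_s$.

**Lemma 4.3.** *Let $(Y_s,A_s)$, $0\le s\le g$, be a tower of pairs whose maps are zero on relative homology. Let $f_s:(Y_s,A_s)\to(C_s,*)$ be a map of towers. Let $\varphi$ and $\varphi'$ be sections of $S^V\wedge Z$ and $S^{V+f_0^*\gamma}\wedge Z$ over $Y_0$ that agree over $A_0$. Then $f_g^*o_g\cdot\varphi=\varphi'$ over $Y_g$, with coefficients in $Z\wedge Q_g$.*

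A homotopy commutative map of towers suffices, since it can be rectified.

*Proof.* Fix a homotopy between $\varphi$ and $\varphi'$ over $A_0$. It defines relative classes

$$D_s=f_s^*o_s\cdot\varphi-\varphi'\in\pi_0\Gamma(Y_s,A_s;V+f_s^*\gamma;Z\wedge Q_s),$$

where $D_0=0$ because $Q_0=0$. Suppose $D_s=0$. The relative class $f_s^*o_{s+1}\cdot\varphi-\varphi'$ reduces to $D_s$, so it comes from coefficients in $Z\wedge I^s\wedge H$. Its pullback $D_{s+1}$ vanishes by (3.4). ∎

**Proposition 4.4.** *Let $V,V'\in R_+$ with $V'-V\in\mathfrak a_k$. Let $\varphi,\varphi'$ be sections of $S^V\wedge Z$ and $S^{V'}\wedge Z$ over $P$ that agree over $P^{2k-1}$ under the linear isomorphism. Let $E\in\mathfrak a_k$ satisfy*

$$\Psi E\equiv\psi^p(V'-V)\pmod{\mathfrak a_l}.$$

*Suppose the class of $E$ in $[T,b]$ has Adams filtration at least $g$, where $1\le g\le2k$. Then over $P^{2l-1}$ the difference*

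$$\alpha(E)\,\psi^*\varphi-\psi^*\varphi',$$

*formed using the linear isomorphism, lifts to $Z\wedge I^g$.*

*Proof.* We apply Lemma 4.3 twice.

For $0\le s\le2k$, consider the vector bundle $W_s=sL\oplus(2k-s)L^p$ over $P$. Let $A_s=S(W_s)$ be its sphere bundle, and put

$$Y_s=A_s\cup D(W_s)|_{P^{2(l-k)-1}}.$$

Raising one coordinate to the $p$-th power and rescaling gives maps $(Y_{s+1},A_{s+1})\to(Y_s,A_s)$ over $P$. They have fibre degree $p$, so they are zero on relative homology. Each $Y_s/A_s$ has dimension $4l-2$.

The pair $(D(2kL),S(2kL))$ is equivalent to $(P,P^{2k-1})$. Its relative skeleton $(Y_{2k},A_{2k})$ is therefore equivalent over $P$ to $(P^{2l-1},P^{2k-1})$. Since $W_0=\psi^*(2kL)$, there is also a map $(Y_0,A_0)\to(P,P^{2k-1})$ covering $\psi$.

Pulling back $V'-V$ along this last map gives $f_0:Y_0/A_0\to B_0$. The tower maps are zero on homology, so $f_0$ lifts successively to compatible maps $f_s:Y_s/A_s\to B_s$, and hence to $C_s$. Let $f:T\to C_g$ be the pullback of $f_g$ to $Y_{2k}/A_{2k}$. Lemma 4.3 gives

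$$f^*o_g\cdot\psi^*\varphi=\psi^*\varphi'\quad\text{over }P^{2l-1},\text{ with coefficients in }Z\wedge Q_g.\tag{4.1}$$

Next take the tower of $(4l-2)$-skeleta of the $B_s$, relative to their base points. Map it to the tower $C_s$ by $\Psi$, and use the sections $1$ and $\alpha(\gamma)$. By hypothesis $E$ lifts to a map $E_g$ from $T$ to the $(4l-2)$-skeleton of $B_g$. Lemma 4.3 gives

$$(\Psi E_g)^*o_g=\alpha(E)\quad\text{over }P^{2l-1},\text{ with coefficients in }Q_g.\tag{4.2}$$

The maps $f$ and $\Psi E_g$ have the same image in $[T,b]$. By Lemma 4.2(a) they become homotopic in $C_{g-1}$, where $o_g$ is defined. Such a homotopy gives a bundle isomorphism $\Psi E\cong\psi^p(V'-V)$ over $P^{2l-1}$ carrying $(\Psi E_g)^*o_g$ to $f^*o_g$. By uniqueness, it is the linear isomorphism. So (4.1) and (4.2) show that the difference vanishes with coefficients in $Z\wedge Q_g$. ∎

## 5. Arithmetic of multidegrees

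For $f=\sum c_ay^a\in\mathbb Q[[y]]$, put $w_\omega(f)=\inf_a(\nu(c_a)+\omega a)$. Write $w=w_\beta$ and $w'=w_{p\beta}$.

The polynomial $\psi^py=y_p$ is monic of degree $p$. Its nonzero roots are the numbers $\xi+\xi^{-1}-2$, with $\xi^p=1\ne\xi$, and these have valuation $\beta$. Thus

$$w(\psi^pf)\ge w'(f),\qquad w'(f)\ge w(f)+2k\quad\text{if }f\in y^k\mathbb Q[[y]].\tag{5.1}$$

Since $\nu(2/(2a)!)\ge-\beta(a-1)$, formula (2.1) shows that $y/z$ is a unit in the ring of series $\sum c_az^a$ with $\nu(c_a)\ge-\beta a$. So **$w$ can equally be computed in the coordinate $z$**. In this coordinate $\Psi z^a=(q^{2a}-1)z^a$.

Put $\varepsilon=1$ for odd $p$, and $\varepsilon=3$ for $p=2$.

**Lemma 5.1.** *If $\tau=\sum_{a\ge k}g_ay^a$ with $k\ge1$, then*

$$\nu(g_a)\ge w(\Psi\tau)-\beta a-\varepsilon-\nu(a),\qquad w'(\tau)\ge w(\Psi\tau)+2k-\varepsilon-\lfloor\log_pk\rfloor.$$

*Proof.* By (3.1), $w(z\,d\tau/dz)\ge w(\Psi\tau)-\varepsilon$. The series $y\,d\tau/dy$ differs from $z\,d\tau/dz$ by a unit of the ring just described. This gives the first inequality. The second follows because $2a-\nu(a)\ge2k-\lfloor\log_pk\rfloor$ for $a\ge k$. ∎

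For $f\in R_+$ define

$$\mu(f)=-\frac1{2p}\sum_{\xi^p=1}f(\xi+\xi^{-1}-2)\in\mathbb Q_p.$$

Then $\mu(y_e)$ is $1$ if $p\nmid e$, and $0$ otherwise. Moreover

$$\mu(\Psi R_+)=0,\qquad\nu(\mu(f))\ge w(f)-\nu(2p).\tag{5.2}$$

Equality holds for $f=y^a$ when $\beta a\in\mathbb Z$, because $(\xi-1)^{p-1}/(-p)\equiv1$ modulo $\xi-1$ for $\xi\neq1$.

**Lemma 5.2.** *Let $f\in R_+$ satisfy $\psi^pf\in\Psi R_++y^lR$, and put $k=\lceil l/p\rceil$. Then*

$$f\in\Psi R_++y^kR,\qquad\psi^pf\in\Psi R_++\mathfrak a_l.$$

*If $p=2$ and $l$ is even, then $f\in\Psi R_++(2y^k,y^{k+1})$.*

*Proof.* We first prove the following statement.

$(*)$ *If $f=cy^k+\cdots\in y^kR$, then the coefficients of $\psi^p\Psi^{-1}f$ in degrees below $pk$ are integral, with one exception: for $p=2$, the coefficient of $y^{2k-1}$ is congruent to $c/2$ modulo $\mathbb Z_{(2)}$.*

Write $\Psi^{-1}f=\sum_{a\ge k}g_ay^a$ and $y_p=y^pF(1/y)$. The coefficient of $t^e$ in $F(t)$ has valuation at least $\beta e$. Differentiating $F^a$ shows that, for $e\ge 1$, its coefficient of $t^e$ has valuation at least $\nu(a)-\nu(e)+\beta e$.

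Let $s\ge1$ and $e=p(a-k)+s$. By Lemma 5.1, the contribution of $g_ay_p^a$ to the coefficient of $y^{pk-s}$ has valuation at least

$$-\varepsilon+2(a-k)+\beta s-\nu(e)\ \ge\ -\varepsilon+(a-k)+(\beta-1/p)s,$$

where we used $\nu(e)\le e/p$. The right side exceeds $-1$ unless $p=2$ and $s=1$. In that case the left side is $2(a-k)-1$, which is positive for $a>k$. For $a=k$ the contribution is $4kc/(3^{2k}-1)$, of valuation $\nu(c)-1$. This proves $(*)$.

Put $m=p(k-1)$. By $(*)$, $\psi^p$ induces a homomorphism $J_k\to J_{m+1}$. We show that it is injective by counting. Formula (3.1) gives

$$|J_{m+1}|/|J_k|=p^{\lfloor\beta m\rfloor}.$$

In the cokernel, $y_e$ equals $y$ if $p\nmid e$, and $0$ otherwise. So the cokernel is generated by $y$, and $\mu(y^a)y=0$ in it for every $a>m$. Take the least $a>m$ with $\beta a\in\mathbb Z$. Then $\nu(\mu(y^a))=\beta a-\nu(2p)=\lfloor\beta m\rfloor$. Thus the cokernel has order at most $p^{\lfloor\beta m\rfloor}$, which proves injectivity.

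Since $m+1\le l$, the first assertion follows. We may therefore assume $f=cy^k+\cdots\in y^kR$. Only $p=2$ needs further argument. If $l=2k$, the hypothesis and $(*)$ force $c$ to be even. If $l=2k-1$, remove from $\psi^2\Psi^{-1}f$ its terms of degree below $l$, which are integral, and apply $\Psi$. By $(*)$ and (3.1), the result has coefficient of $y^l$ divisible by $4$, so it lies in $\mathfrak a_l$. ∎

### Dividing the degrees by powers of $p$

Let $r_i$ and $r_i'$ be the numbers of entries of $\underline d$ and $\underline d'$ divisible by $p^{i+1}$. **Assume for now that these sequences differ.** Let $j\ge 0$ be least with $r_j\ne r_j'$, and put $\rho=|r_j-r_j'|$.

For $0\le i\le j$, let $\underline d^{(i)}$ consist of the numbers $d_a/p^i$ for those $d_a$ divisible by $p^i$. Define $\underline d'^{(i)}$ likewise. These two lists have the same length, and their total degrees have the same valuation $v_i$. Put

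$$\zeta_i=V_{\underline d'^{(i)}}-V_{\underline d^{(i)}},\qquad l_i=\lceil l_0/p^i\rceil.$$

For $i<j$ we have $v_i=r_i+v_{i+1}$ and $\zeta_i\equiv\psi^p\zeta_{i+1}$ modulo $\Psi R_+$. Also $\mu(\zeta_j)=\pm\rho$.

Put $j_0=j$ for odd $p$, and $j_0=j-1$ for $p=2$. **Assume also that $j_0\ge0$**, and put

$$K=l_{j_0},\qquad\lambda=1+\lfloor\log_pK\rfloor.$$

**Proposition 5.3.**

(a) *We have $\nu(\rho)\ge\beta K-1$ for odd $p$, and $\nu(\rho)\ge K-1$ for $p=2$.*

(b) *For $0\le i\le j_0$ there is $\tau_i\in y^{l_i}\mathbb Q[[y]]$ with*

$$\Psi\tau_i\in\mathfrak a_{l_i},\qquad\Psi\tau_i\equiv\zeta_i\pmod{\Psi R_+},\qquad w'(\tau_i)\ge p\beta l_i-\lambda.$$

*Proof.* Start from $\zeta_0\in y^{l_0}R$ and apply Lemma 5.2 repeatedly. This gives $\zeta_i\in\Psi R_++y^{l_i}R$ for $i\le j$, and $\zeta_i\in\Psi R_++\mathfrak a_{l_i}$ for $i\le j_0$.

Choose $\tau_j\in y^{l_j}\mathbb Q[[y]]$ with $\Psi\tau_j\equiv\zeta_j$. For odd $p$, $w(\Psi\tau_j)\ge\beta K$. For $p=2$ we can arrange $w(\Psi\tau_j)\ge K+1$. This is automatic for odd $K$, and follows from the last assertion of Lemma 5.2 for even $K$. Now (5.2) gives (a).

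For $i<j$, let $\tau_i$ be the part of $\psi^p\tau_{i+1}$ in degrees at least $l_i$. The discarded part is integral because $\zeta_i\in\Psi R_++y^{l_i}R$. So $\Psi\tau_i\equiv\zeta_i$, and $\Psi\tau_i\in\mathfrak a_{l_i}$ by (3.2). By (5.1),

$$w'(\tau_i)\ge w'(\tau_{i+1})+2l_i.\tag{5.3}$$

For odd $p$, Lemma 5.1 gives the required bound at $i=j$. For $p=2$, put $k=l_j=\lceil K/2\rceil$. Lemma 5.1 gives

$$w'(\tau_j)\ge K+2k-2-\lfloor\log_2k\rfloor\ge2K-\lambda,$$

as one checks for each parity of $K$. Then (5.3) gives the bound at $i=j-1$. In both cases the bound passes to smaller $i$ by (5.3), since $pl_{i+1}\ge l_i$. ∎

The next result says that unequal valuations force the total degree to be highly divisible.

**Proposition 5.4.** *Let $0\le i\le j$ and $h=j-i$. Then $v_i\ge(h+1)(\rho+1)$. If $h\ge1$, then also*

$$v_i>\begin{cases}l_i/p+1+\rho&p\text{ odd},\\ l_i+\rho+\tfrac12(h-1-\log_2K)&p=2.\end{cases}$$

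*Proof.* Since $v_j>0$, both $r_j$ and $r_j'$ are positive. So $v_j\ge\max(r_j,r_j')\ge\rho+1$. This settles $h=0$. Assume $h\ge1$.

*Step 1: comparing valuations.* List the entries of $\underline d^{(i)}$ and $\underline d'^{(i)}$ divisible by $p$ as $e_1,\dots,e_r$ and $e_1',\dots,e_r'$, in order of increasing valuation. The lists have equally many entries of each valuation below $h$. Their numbers of entries of valuation $h$ differ by $\rho$. By symmetry, suppose the first list has more.

Let $c$ be the number of $e_a$ of valuation at most $h$, and put $N=\nu(e_1\cdots e_c)$. Then $N\ge c$, $N\ge h\rho$, and $\nu(e_1'\cdots e_c')\ge N+\rho$. The full products have equal valuation, so $c<r$. Hence

$$v_i\ge N+\rho+h+1\ge(h+1)(\rho+1).\tag{5.4}$$

Put $F=\prod(1-e_a^2t)$ and $G=\prod(1-e_a'^2t)$. The coefficient of $t^c$ has valuation exactly $2N$ in $F$, and larger valuation in $G$. We have

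$$F/G=\exp\sum_{a\ge1}\Delta_at^a/a,\qquad\Delta_a=\sum_s(e_s'^{2a}-e_s^{2a}).$$

So some $a\le c$ has $\nu(\Delta_a/a)\le2N$, since otherwise $F\equiv G$ modulo $(p^{2N+1},t^{c+1})$. By (2.1),

$$\psi^p\zeta_{i+1}=\sum_{a\ge1}\frac{\Delta_a}{a}\,\frac{z^a}{(2a-1)!}.$$

Using (5.1), we obtain an integer $1\le a\le N$ with

$$2N\ge w'(\zeta_{i+1})-\beta a+\nu((2a-1)!).\tag{5.5}$$

*Step 2: estimating $\zeta_{i+1}$.* Regard $\mathbb Z[y]$ as the ring of symmetric Laurent polynomials in $L$. Let $U$ be Dwork's operator, sending $L^e$ to $L^{e/p}$ if $p\mid e$, and to $0$ otherwise. Then $\zeta_{s+1}=U\zeta_s$ for $s<j$. For $0<\omega\le\beta$ we claim that

$$w_{p\omega}(Uf)\ge w_\omega(f)-\delta(\omega),\qquad\delta(\omega)=\begin{cases}\omega/\beta&p\text{ odd},\\ \max(0,\omega-1)&p=2.\end{cases}$$

It suffices to check this for $f=y^s$. For $s<p$ we have $U(y^s)=(-1)^s\binom{2s}{s}$, which is divisible by $p$ when $2s\ge p$. This gives the claim for $s<p$. The general case follows by induction from $U(y_pf)=y\,Uf$, because $y_p$ is monic of degree $p$ and $w_\omega(y_p)=p\omega$.

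Apply the claim with $\omega=\beta/p^i,\dots,\beta/p,\beta$, starting from $\zeta_0\in y^{l_0}\mathbb Z[y]$. Since $l_0/p^i>l_i-1$, we get

$$w'(\zeta_{i+1})>\beta(l_i-1)-\frac p{p-1}\quad(p\text{ odd}),\qquad w'(\zeta_{i+1})\ge2l_i-2\quad(p=2).$$

For $p=2$ we used that $w'$ takes integer values.

*Step 3: conclusion.* For odd $p$, (5.5) gives $p\beta N\ge w'(\zeta_{i+1})$. So $N>(l_i-1)/p-1/2>l_i/p-1$, and (5.4) gives the result.

For $p=2$, Legendre's formula gives $\nu((2a-1)!)\ge2a-1-\log_2(2a)$. So (5.5) gives $2N\ge2l_i-3-\log_2(2N)$. If $N<l_i$, then $2N<2l_i\le2^hK$, and therefore

$$N>l_i-\tfrac12(3+h+\log_2K).$$

This also holds trivially if $N\ge l_i$. Now apply (5.4). ∎

## 6. Proof of Theorem 3

**Proposition 6.1.** *Under the assumptions of §5, let $0\le i\le j_0$. Any models $(V,\varphi)$ of $\underline d^{(i)}$ and $(V',\varphi')$ of $\underline d'^{(i)}$ with $V'-V\in\mathfrak a_{l_i}$ are $l_i$-matched.*

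*Proof.* We use descending induction on $i$. Put $l=l_i$, $h=j-i$ and $g=\sigma(l)-v_i$.

*The initial cases.* If $g\le0$, Corollary 3.2 applies. By Propositions 5.3(a) and 5.4, this covers the following cases.

* $p$ odd and $h=0$: here $\sigma(l)\le\nu(\rho)+2\le\rho+1\le v_i$.
* $p=2$ and $h=1$: here $\sigma(l)\le2K+1\le2(2^{K-1}+1)\le v_i$.
* $p=2$ and $h=2$: here $\sigma(l)\le\sigma(2K)=4K\le3(2^{K-1}+1)\le v_i$.
* $l=1$: here $\sigma(1)\le2\le v_i$ for odd $p$, and $\sigma(1)=3<4\le v_i$ for $p=2$.

So assume $g\ge1$. Then $i<j_0$, and $k=l_{i+1}=\lceil l/p\rceil$ satisfies $k<l\le pk$. If $p=2$, then $h\ge3$.

*The missing filtration.* We claim that

$$g\le2k-\lambda\quad(p\text{ odd}),\qquad g\le2k-1-\max(\lambda,2)\quad(p=2).\tag{6.1}$$

For odd $p$, Proposition 5.3(a) gives $K\le(p-1)(\nu(\rho)+1)/2<p^{\nu(\rho)+1}$. Hence $\lambda\le\nu(\rho)+1\le\rho$. Since $\beta\le3/p$, Proposition 5.4 gives

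$$g<\beta l-l/p-\rho\le2l/p-\lambda\le2k-\lambda.$$

For $p=2$ we have $\sigma(l)=l+2k$. Proposition 5.4 gives

$$v_i-l>2^{K-1}+1-\tfrac12\log_2K\ge\max(\lambda,2).$$

As $v_i-l$ is an integer, (6.1) follows.

*The inductive step.* Choose models $(V_1,\varphi_1)$ of $\underline d^{(i+1)}$ and $(V_1',\varphi_1')$ of $\underline d'^{(i+1)}$ with $V_1'-V_1=\Psi\tau_{i+1}$. By induction their sections have lifts $\tilde\varphi_1,\tilde\varphi_1'$ to $I^{v_{i+1}}$ that agree over $P^{2k-1}$.

Write $(V,\varphi)$ and $(V',\varphi')$ in the form (3.3), with parameters $A$ and $A'$, and put $E=A-A'$. Then

$$V'-V=\psi^p(V_1'-V_1)-\Psi E.$$

So $\Psi E\equiv\psi^p(V_1'-V_1)$ modulo $\mathfrak a_l$, and $E\equiv\psi^p\tau_{i+1}$ modulo $y^l$. In particular $E=\sum_{a\ge k}c_ay^a$. By (5.1) and Proposition 5.3(b),

$$\nu(c_a)+\beta(a-k)\ge2k-\lambda\qquad(k\le a<l).$$

By (6.1) and Lemma 4.2(b), each of these terms lies in $\mathfrak a_k$ and has filtration at least $g$. The only other term that can survive modulo $\mathfrak a_l$ is $c_ly^l$, when $p=2$ and $l=2k-1$. It has filtration at least $2k-3\ge g$.

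Proposition 4.4 now applies with $Z=I^{v_{i+1}}$. Multiply its conclusion by $\alpha(A')\tilde\varphi_p^{\,r_i}$. The sections

$$\alpha(A)\,\tilde\varphi_p^{\,r_i}\,\psi^*\tilde\varphi_1\qquad\text{and}\qquad\alpha(A')\,\tilde\varphi_p^{\,r_i}\,\psi^*\tilde\varphi_1'$$

are lifts of $\varphi$ and $\varphi'$ to $I^{v_i}$, and their difference over $P^{2l-1}$ lifts to $I^{v_i+g}$. This difference has degree zero, and $v_i+g=\sigma(l)$. It vanishes by Lemma 3.1. ∎

*Proof of Theorem 3 at $p$.* We drop the assumptions of §5 and write $l=l_0\ge2$, so that $n\le2l-1$. There are three cases.

**Case 1: the sequences $(r_i)$ and $(r_i')$ differ, and $j_0\ge0$.** By Proposition 5.3(b) and (3.2), $\zeta\in\mathfrak a_l$. So $\theta$ is the linear isomorphism followed by the unit of $M$. After dividing by the same unit, $\varphi_{\underline d}$ and $\varphi_{\underline d'}$ are the sections of models. Proposition 6.1 with $i=0$ gives the result.

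**Case 2: $p=2$ and $r_0\ne r_0'$.** By (5.2), $\rho=|\mu(\zeta)|$ is divisible by $4^{l-1}$. Both $r_0$ and $r_0'$ are positive, so

$$\nu(d)\ge\rho+1\ge4^{l-1}+1\ge\sigma(l).$$

The class $\theta\varphi_{\underline d}-\varphi_{\underline d'}$ has degree zero and lifts to $M\wedge I^{\nu(d)}$. It vanishes by Lemma 3.1.

**Case 3: $r_i=r_i'$ for all $i$.** Iterating (3.3) shows that $\underline d$ and $\underline d'$ have the same models. Since their total degrees agree,

$$\zeta=\Psi E,\qquad\varphi_{\underline d'}=\alpha(E)\varphi_{\underline d}$$

for some $E\in R_+$. By triangularity $E\in y^lR$, and by (3.2) $\zeta\in\mathfrak a_l$. If $E|_{P^n}=0$, then $\alpha(E)|_{P^n}$ is the unit section under the linear trivialisation, and we are done.

Otherwise $p=2$, $n=2l-1$ with $l\ge3$ odd, and the coefficient of $y^l$ in $E$ is odd. The coefficient of $y^l$ in $\zeta$ then has valuation $3$.

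We claim that $d$ is even. If all the degrees were odd, $\zeta$ would change sign under $L\mapsto-L$, that is, under $y\mapsto-4-y$. It would then be divisible by $y^l(y+4)^l$ in $\mathbb Z[y]$. Its coefficient of $y^l$ would be divisible by $4^l$, a contradiction.

The bundle $E|_{P^n}$ is pulled back from the generator of $\pi_{2n}BSO=\mathbb Z/2$, which is killed by $\Psi$. The section $\alpha$ defines a based map $BSO\to G/O$. It sends this generator to the image of some $\kappa\in\pi_{2n}SG=\pi_{2n}^s$. Since $\pi_{2n}SO=0$, we have $2\kappa=0$.

Under the linear trivialisation, $\alpha(E)|_{P^n}-1$ is the pullback of $\kappa$ from the top cell. Hence $\varphi_{\underline d'}-\theta\varphi_{\underline d}$ is the image of $d\kappa$ under

$$\pi_{2n}^s=\pi_0\Gamma(P^n,P^{n-1};V_{\underline d'};S)\longrightarrow\pi_0\Gamma(P^n;V_{\underline d'};S).$$

As $d$ is even, $d\kappa=0$.

This proves Theorem 3 at every prime, and with it Theorems 1 and 2. ∎

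## References

[BHS] R. Burklund, J. Hahn, A. Senger, *On the boundaries of highly connected, almost closed manifolds*, arXiv:1910.14116.

[Ca] G. Carlsson, *Equivariant stable homotopy and Segal's Burnside ring conjecture*, Ann. of Math. 120 (1984), 189–224.

[CLM] F. Cohen, T. Lada, J. P. May, *The homology of iterated loop spaces*, Lecture Notes in Math. 533, Springer, 1976.

[CN] D. Crowley, Cs. Nagy, *The smooth classification of 4-dimensional complete intersections*, Geom. Topol. 29 (2025); arXiv:2003.09216.

[Fa] F. Fang, *Topology of complete intersections*, Comment. Math. Helv. 72 (1997), 466–480.

[FK] F. Fang, S. Klaus, *Topological classification of 4-dimensional complete intersections*, Manuscripta Math. 90 (1996).

[FW] F. Fang, J. Wang, *Homeomorphism classification of complex projective complete intersections of dimensions 5, 6 and 7*, Math. Z. 266 (2010).

[Fu] M. Fujii, *$K_O$-groups of projective spaces*, Osaka J. Math. 4 (1967).

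[Ju] P. Jupp, *Classification of certain 6-manifolds*, Proc. Cambridge Philos. Soc. 73 (1973).

[Kr] M. Kreck, *Surgery and duality*, Ann. of Math. 149 (1999), 707–754.

[N1] Cs. Nagy, *Extended surgery theory for simply-connected $4k$-manifolds*, arXiv:2402.13394.

[N2] Cs. Nagy, *Realising automorphisms of the extended intersection form by diffeomorphisms*, arXiv:2608.24617.

[Qu] D. Quillen, *The Adams conjecture*, Topology 10 (1971).

[Ra] D. Ravenel, *Complex cobordism and stable homotopy groups of spheres*, 2nd ed., AMS Chelsea, 2004.

[Sh] W. Shen, *The smooth classification of complete intersections in low dimensions*, arXiv:2612.04398.

[St] R. Stong, *Determination of $H^*(BO(k,\dots,\infty),\mathbb Z_2)$ and $H^*(BU(k,\dots,\infty),\mathbb Z_2)$*, Trans. Amer. Math. Soc. 107 (1963).

[Sz] S. Stolz, *Hochzusammenhängende Mannigfaltigkeiten und ihre Ränder*, Lecture Notes in Math. 1116, Springer, 1985.

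[Wa] C. T. C. Wall, *Classification problems in differential topology V: On certain 6-manifolds*, Invent. Math. 1 (1966).
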